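\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\nb}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\lsm}{\lesssim}
\newcommand{\om}{\omega}
\newcommand{\vs}{\varsigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newtheorem{thm}{Theorem}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\title{Anomalous dissipation and uniform Besov regularity of unforced Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every small viscosity we construct a smooth solution of the unforced Navier--Stokes equations on $\T^3$ that loses almost all of its kinetic energy at a nearly constant rate. The solutions are bounded, uniformly in the viscosity, in $L^\infty_{t,x}$ and in $L^\infty_tB^\sigma_{3,\infty}$ for some $\sigma>0$. This proves the K41--Onsager conjecture for Navier--Stokes with its H\"older bound weakened to a Besov bound of positive order. The inviscid limits are globally dissipative Euler flows.

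The energy cascade is driven by unstable rows of vortex dipoles. We decouple the rows by a shielding construction, and we follow them with exact solutions for a number of turnover times that is a power of the Reynolds number.
\end{abstract}

\section{Introduction}

This paper concerns smooth solutions of the Navier--Stokes equations
\begin{equation}\label{NS}
\pr_tu+u\cdot\nb u+\nb p=\nu\Delta u,\qquad \operatorname{div}u=0
\end{equation}
on $I\times\T^3$, where $I$ is a bounded interval and $\T=\R/\Z$. There is no force and no boundary. The kinetic energy $\frac12\int|u|^2dx$ decreases at the rate $\nu\int|\nb u|^2dx$. A family of solutions has \emph{anomalous dissipation} if the energy lost during $I$ does not tend to zero with $\nu$.

This property is easy to arrange if the data may oscillate at frequency $\nu^{-1/2}$. Turbulence theory asks in addition that the small scales hold little energy at every time, so that the dissipated energy has to be supplied continually by a cascade. We express this through the seminorm of $B^\sigma_{p,\infty}$, which is $\sup_h|h|^{-\sigma}\|\delta_hu\|_{L^p}$ with $\delta_hu=u(\cdot+h)-u$.

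\begin{thm}\label{thm:short}
There are $\sigma>0$ and a bounded interval $I$ such that, for all sufficiently small $\nu$, the equations \eqref{NS} have smooth solutions $u^\nu$ on $I\times\T^3$ with
\[
\sup_\nu\big(\|u^\nu\|_{L^\infty_{t,x}}+\|u^\nu\|_{L^\infty_tB^\sigma_{3,\infty}}\big)<\infty,\qquad
\liminf_{\nu\to0}\ \nu\int_I\int_{\T^3}|\nb u^\nu|^2\,dx\,dt>0 .
\]
\end{thm}

More precise statements are given in Section~\ref{sec:results}.

\subsection{Motivation}

A weak Euler flow of class $L^3_{t,x}$ is \emph{globally dissipative} if
\begin{equation}\label{LEI}
D:=-\pr_t\tfrac{|u|^2}2-\operatorname{div}\big[(\tfrac{|u|^2}2+p)u\big]\geq0 .
\end{equation}
Isett \cite{Is} constructed the first continuous flows of this kind with $D\neq0$. One of his motivations was the following interpretation of the theories of Kolmogorov and Onsager.

\begin{conj}[K41--Onsager conjecture, {\cite[Conjecture 2]{Is}}]\label{conj}
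Some sequence of suitable weak solutions of \eqref{NS} with $\nu\to0$ is bounded in $L^\infty_tC^{1/3}_x$ and has anomalous dissipation.
\end{conj}

The data may depend on $\nu$. Isett notes that the conjecture can be posed in other norms. In particular, a bound in $L^3_tB^\sigma_{3,\infty}$ with any $\sigma>0$ gives compactness, and hence a globally dissipative Euler flow in the limit. The weak Kolmogorov hypothesis of Chen and Glimm \cite{CG} plays a similar role. A bound with $\sigma>1/3$ excludes anomalous dissipation \cite{CET,DE}. Theorem~\ref{thm:short} shows that a bound with small $\sigma$ does not, even when it holds uniformly in time.

\subsection{Previous results and the limits of earlier approaches}

Much is known about the inviscid problem. De Lellis and Kwon \cite{DK} raised the H\"older exponent of \cite{Is} from $1/15$ to $1/7$. Giri, Kwon and Novack \cite{GKN} reached every exponent below $1/3$ in the $L^3$ scale. Buckmaster and Vicol \cite{BV} obtained H\"older Euler flows as limits of weak Navier--Stokes solutions, but those solutions lie outside the Leray--Hopf theory.

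Anomalous dissipation of passive scalars is proved in \cite{DEIJ,CCS,EL,AV}, and in \cite{BSW} the drift is a weak Euler flow. Bru\`e and De Lellis \cite{BD} obtained anomalous dissipation for the \emph{forced} Navier--Stokes equations from flows $u=(v,\theta)(t,x_1,x_2)$, whose third component is a passive scalar. Nearly Onsager-critical forced examples are given in \cite{BCCDS,CP}. In these works $v$ is prescribed and the force is its residual. Without a force, Jeong and Yoneda \cite{JY} proved enhanced dissipation at a rate that still vanishes with $\nu$. The recent paper \cite{BBT} lists anomalous dissipation for unforced Leray--Hopf solutions as open.

\subsubsection{Main difficulties}

Under the bound of Theorem~\ref{thm:short}, the scales below $\ell$ hold energy $O(\ell^{2\sigma})$, so their content must be renewed about $\ell^{-2\sigma}$ times. The solution must therefore be controlled for a number of turnover times that is a power of $1/\nu$. Over such a time, Gronwall's inequality multiplies the errors of an approximate solution by $\exp(\nu^{-c})$.

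Long-time results for concentrated vortices, such as \cite{DG,Me}, treat a fixed number of vortices. We need a number that grows like a power of $1/\nu$, at many scales, in an unstable arrangement. Moreover, the disturbance that a large vortex causes at a distance does not decrease with $\nu$, whereas the smallest vortices must stay in place to within a power of $\nu$.

\subsection{Main results and new ideas}\label{sec:results}

\begin{thm}\label{thm:main}
There is $\sigma>0$ with the following property. For every $0<\ep<1/4$ there are $C,\nu_0>0$ such that, for each $0<\nu\leq\nu_0$, the equations \eqref{NS} have a smooth solution on $[0,1-\ep]\times\T^3$ satisfying
\begin{equation}\label{main}
|u^\nu|\leq C,\qquad\|\delta_hu^\nu(t)\|_{L^p}\leq C|h|^{3\sigma/p},\qquad
\Big|\frac12\int_{\T^3}|u^\nu(t)|^2dx-(1-t)\Big|\leq\ep
\end{equation}
for all $t$, all $h$ and all $1\leq p<\infty$.
\end{thm}

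\begin{thm}\label{thm:limit}
Every sequence $\nu\to0$ has a subsequence along which these solutions converge in $C_tL^p_x$ for all $p<\infty$. The limit is a bounded, globally dissipative Euler flow obeying \eqref{main}. Its dissipation measure $D$ is the weak limit of $\nu|\nb u^\nu|^2$, is nonzero, and is supported on a plane moving at unit speed.
\end{thm}

We do not prove Conjecture~\ref{conj} in its H\"older form. Our exponent $\sigma$ is very small, and we obtain no uniform modulus of continuity. Our solutions are independent of $x_3$, and Proposition~\ref{prop:obstruction} shows that no such solutions can reach the exponent $1/3$.

The construction is easiest to describe in a frame where the fluid moves upward with velocity $e_2$ through a thin horizontal front. The front consists of periodic rows of vortex dipoles, which swim against the stream and drift to the left or to the right. A row delays each passing particle by an amount that depends on its streamline. This is the drift studied by Darwin \cite{Da}, and it acts on the third component $\theta$ as a shear map. Rows of decreasing spacing then produce a cascade by alternating shears, as in \cite{DEIJ,EL}, but with all scales active at all times.

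Two new steps turn this picture into an unforced solution.

The first is \emph{shielding}. We surround each row by much finer rows whose circulations are tuned to cancel its far field. The resulting blocks can be placed side by side with an interaction smaller than any power of $\nu$.

The second is a \emph{shadowing} argument. We solve the linearized equations for the vortex positions as an elliptic system in space-time, with bounds that do not depend on the number of vortices. The shapes of the vortices are controlled by an energy--enstrophy functional.

The remaining tools have a history. Functionals of this type go back to Arnold \cite{Ar}; see \cite{AC} for the Bessel profile we use. Periodic rows with finite cores are constructed in \cite{Ga}. We select the data by a topological argument, as is done for unstable solitons in \cite{CMM}; see \cite{DDMP} for degree theory applied to vortex pairs. The random phases of our shears are due to Pierrehumbert \cite{Pi}, and related studies of the scalar spectrum in random shears are \cite{Ro,BC}.

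\subsection{Outline}

Section~\ref{sec:rows} defines rows, blocks and fronts. The Main Lemma is stated in Section~\ref{sec:ML} and proved in Section~\ref{sec:proofML}. Section~\ref{sec:obstruction} proves the obstruction just mentioned. Section~\ref{sec:proofMT} constructs the third component and proves Theorems~\ref{thm:main} and~\ref{thm:limit}, which contain Theorem~\ref{thm:short}.

\subsection{Notation}

We identify $x=(x_1,x_2)$ with $x_1+ix_2$ and put $x^\perp=(x_2,-x_1)$. A stream function $\Psi$ has velocity $\nb^\perp\Psi$ and vorticity $-\Delta\Psi$. The Green functions of the plane and of the cylinder $(\R/N\Z)\times\R$ are
\[
G=-\tfrac1{2\pi}\log|x|,\qquad G_N=-\tfrac1{2\pi}\log|\sin(\pi x/N)|,
\]
and $G_\T$ is that of the two-dimensional torus. The same letters denote the convolution operators. We write $f_\pm=\max(\pm f,0)$. A quantity is $O(\ell^\infty)$ if it is at most $C_n\ell^n$ for every $n$, with $C_n$ depending only on $n$ and the numbers $a,r$ fixed below. The letter $\gamma$ denotes a positive exponent that may decrease from line to line.

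\section{Rows, Blocks and Fronts}\label{sec:rows}

Let $a>0$ be small, and let $r>0$ be small depending on $a$. Both are fixed in Section~\ref{sec:proofML}. Put $b=ae^{i\pi/6}$ and $\la=\rho_0/r$, where $\rho_0$ is the first zero of the Bessel function $J_0$. For $j=(I,\vs_j)\in\Z/N\Z\times\{\pm1\}$ let
\[
X_j=I+\vs_jb/2,\qquad B_j=B(X_j,3r).
\]
The function $\Psi_0=-x_1-cx_2$ is the stream function of the uniform flow $(-c,1)$. The constant $c$ is determined in Proposition~\ref{prop:perfect}.

\begin{defn}
A \textbf{row} on the cylinder of period $N$ is a vorticity $\om=\sum_j\om_j$ of total integral zero such that
\begin{equation}\label{row}
\om_j=\vs_j\la^2(\varphi_j)_+1_{B_j},\qquad\varphi_j=\vs_j\Psi-\kappa_j,\qquad\Psi=\Psi_0+\Phi+G_N\om .
\end{equation}
Here the $\kappa_j$ are constants and the \textbf{external field} $\Phi$ is harmonic for $|x_2|\leq1$. The \textbf{cores} are the sets $D_j=B_j\cap\{\varphi_j>0\}$, and their circulations are $\Gamma_j=\int\om_j$.
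\end{defn}

\begin{prop}\label{prop:perfect}
For some $c\simeq1$ there is a row with $N=1$ and $\Phi=0$ in which $\om_j$ has center of mass $X_j$ and circulation $\vs_j\Gamma$, where $\Gamma\simeq a$. It has the following properties.
\begin{enumerate}
\item As $r\to0$, the function $\varphi_j(X_j+r\,\cdot)$ converges in $C^1(B(0,3))$ to a radial function that vanishes on the unit circle and has negative radial derivative away from the origin.
\item Outside the cores, $\Psi$ has exactly two critical points, both nondegenerate saddles. The second component of the velocity is at least $3/4$ for $|x_2|\geq1$.
\item The integrals $\int\om\,e^{\pm2\pi ix}$ are nonzero.
\end{enumerate}
\end{prop}

We call this row, repeated with any period $N$, the \textbf{perfect row}. A row \emph{of spacing $\ell$} is obtained from a row by multiplying lengths and times by $\ell$, which preserves velocities. We refer to the unscaled variables as \emph{row units}. A row of spacing $\ell$ is \textbf{nearly perfect} if $\om$, the $\kappa_j$ and $\Phi$ differ from those of the perfect row by $O(\ell^\infty)$ in the supremum norm on $|x_2|\leq1$.

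Let $\ell_*\leq\ell$ be small powers of two. Put $\ell_{(p)}=\ell^{2^{|p|}}$, and let $P\geq0$ be the least integer with $\ell_{(P)}\leq\ell_*$. Define heights by
\[
H_0=0,\qquad H_{p+1}=H_p+2\ell_{(p)}^{1/8},\qquad H_{-p}=-H_p\qquad(p\geq0).
\]
Then $\ell_{(P)}\geq\ell_*^2$ and $H_P\leq3\ell^{1/8}$.

\begin{defn}\label{def:block}
A \textbf{block} of spacing $\ell$ and resolution $\ell_*$ is a stream function $\Psi$ with the following properties.
\begin{enumerate}
\item $\Psi-\Psi_0$ is $\ell$-periodic in $x_1$ and constant on each side of the strip $|x_2|\leq5\ell^{1/8}$.
\item For $|p|\leq P$, near the line $x_2=H_p$, it is the stream function of a nearly perfect row $\om^p$ of spacing $\ell_{(p)}$. Moreover $-\Delta\Psi=\sum_p\om^p+O(\ell_*^\infty)$.
\item The \textbf{zone} of $\om^p$ is the part of the strip nearer to its line than to the line of any other row. On this zone, $\Psi$ equals the stream function of the perfect row up to a constant and an error $O(\ell_{(p)}^\infty)$ in $C^2$.
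\end{enumerate}
The rows with $p\neq0$ are the \textbf{shields}.
\end{defn}

The velocity $(c,0)+\nb^\perp\Psi(x_1-ct,x_2)$ equals $e_2$ outside the strip. We call its translates \emph{right-moving blocks}. Their images under reflection in $x_1$ are \emph{left-moving blocks}.

\begin{defn}
A \textbf{front} is a velocity $\bar v$ on $\R\times\T^2$ that consists of finitely many moving blocks of a common resolution $\ell_*$, placed in disjoint strips, and equals $e_2$ elsewhere. Its \textbf{weight} is $\sum_R\ell_R^{1/2}$, where $R$ runs over all its rows and $\ell_R$ is the spacing of $R$.
\end{defn}

Two distinct rows of a front lie at distance at least $2\max(\ell_R,\ell_{R'})^{1/8}$. The restriction of $\bar v-e_2$ to the zone of $R$, extended by zero, is bounded, has $L^1$ norm $O(\ell_R)$, and has total variation $O(1)$. A front of weight at most one therefore satisfies
\begin{equation}\label{vreg}
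|\bar v|\lsm1,\qquad\|\delta_h\bar v(t)\|_{L^1}\lsm\sum_R\min(\ell_R,|h|)\leq|h|^{1/2}.
\end{equation}

\section{The Main Lemma}\label{sec:ML}

\begin{lem}[Main Lemma]\label{lem:main}
There are $a,r,\ep_0>0$ and $K_0$ for which the following hold.

\textup{(i)} Blocks exist for all powers of two $\ell_*\leq\ell\leq\ep_0$.

\textup{(ii)} Let $K\geq K_0$, let $\ell_*$ be small depending on $K$, and let $\ell_*^{2K}\leq\nu\leq\ell_*^K$. Let $\bar v$ be a front of resolution $\ell_*$ and weight at most $\ep_0$. Then the unforced two-dimensional Navier--Stokes equations have a solution $v$ on $[0,1]\times\T^2$, smooth for $t>0$, such that
\begin{equation}\label{shadow}
\sup_t\|v-\bar v\|_{H^1}\leq\nu^{3/5},\qquad\|v-\bar v\|_{L^\infty_{t,x}}\leq\nu^{1/2}.
\end{equation}
\end{lem}

It matters that $3/5>1/2$. This will allow us to replace $v$ by $\bar v$ in the equation for the third component.

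\section{Proof of the Main Lemma}\label{sec:proofML}

\subsection{The perfect row}

\begin{lem}\label{lem:gap}
There is $\vartheta<1$ such that $\int\eta G\eta\leq\vartheta(\rho/\rho_0)^2\int\eta^2$ whenever $\eta$ is supported in a disc of radius $\rho$ and is orthogonal to the affine functions.
\end{lem}

\begin{proof}
By scaling we may take $\rho=1$. On functions of integral zero, the form is that of a compact operator. If $k^{-2}$ is an eigenvalue of angular order $n$, matching with the exterior harmonic function gives $J_{n-1}(k)=0$ for $n\geq1$ and $J_1(k)=0$ for $n=0$. The largest eigenvalue is thus $\rho_0^{-2}$, and its eigenspace is spanned by the two first derivatives of $J_0(\rho_0|x|)$. No nonzero element of that space has vanishing first moments. The claim follows by compactness.
\end{proof}

We will twice use the following observation. Let $\varphi$ be $C^1$ on a closed disc, with $\nb\varphi\neq0$ on $\{\varphi=0\}$. If $\|f\|_\infty,\|f'\|_\infty\leq\delta$, then
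\begin{equation}\label{nem}
\|(\varphi+f)_+-(\varphi+f')_+-1_{\varphi>0}(f-f')\|_{L^2}\leq C_\varphi\delta^{1/2}\|f-f'\|_\infty ,
\end{equation}
because the function on the left vanishes outside $\{|\varphi|\leq\delta\}$.

\begin{proof}[Proof of Proposition~\ref{prop:perfect}]
Set $\om_+(x)=\Gamma\la^2\Omega(x')$ with $x'=\la(x-b/2)$, and $\om_-(x)=-\om_+(-x)$. On $B(0,3\rho_0)$ we solve
\[
\Omega=(G\Omega+H\Omega-\kappa-\chi\cdot x')_+,\qquad\int\Omega=1,\qquad\int x'\Omega=0
\]
for $(\Omega,\kappa,\chi)\in L^2\times\R\times\R^2$. Here $\Gamma H\Omega$ is the potential of $\om_-$ and of the periodic copies, minus its value at $x'=0$. The operator $H:L^2\to C^1$ has norm $O_a(r)$.

For $H=0$ a solution is a multiple $\Omega_0$ of $J_0(|x'|)1_{|x'|<\rho_0}$, with $\chi=0$. The linearized system has Fredholm index zero, and its homogeneous form is
\[
\zeta=1_{|x'|<\rho_0}(G\zeta-k-\chi\cdot x'),\qquad\int\zeta=0,\qquad\int x'\zeta=0.
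\]
Pairing with $\nb\Omega_0$ gives $\chi=0$. Pairing with $\zeta$ and using Lemma~\ref{lem:gap} gives $\zeta=0$, and then $k=0$. By \eqref{nem} and the contraction principle, the nonlinear problem is solvable for small $r$. The equation upgrades the convergence $\Omega\to\Omega_0$ from $L^2$ to $L^\infty$, which gives property 1.

The term containing $\chi$ is the stream function of a uniform flow. By oddness, \eqref{row} holds for both cores with this flow. The identity $\int\om_+\nb\Psi=0$ shows that its conjugate velocity is $\frac\Gamma{2i}(\cot\pi b+O_a(r^2))$. Its direction is therefore close to $e^{2\pi i/3}$, and we choose $\Gamma$ so that it has the form $(-c,1)$.

Away from the points $X_j$, the conjugate velocity of the row converges as $r\to0$ to
\[
\tfrac\Gamma{2i}\big[\cot\pi b+\cot\pi(x-b/2)-\cot\pi(x+b/2)\big].
\]
This function vanishes when $\cos2\pi x=\cos\pi b+2\sin^2\pi b/\cos\pi b$, which gives two simple zeros. Near $X_j$ and outside $D_j$, the field of $\om_j$ dominates. For $|x_2|\geq1$ the velocity is $(-c,1)+O(a^2)$. This proves property 2. The integrals in property 3 converge to $\pm2i\Gamma\sin\pi b$.
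\end{proof}

\subsection{The linearized point vortex system}\label{sec:point}

Place point vortices of strength $\vs_j\Gamma$ at the $X_j$. Perturb their positions and strengths by
\[
y_j=z_I+\vs_jbq_I/2,\qquad\mu_j=\Gamma(\vs_js_I+m_I),
\]
where $z,q$ are complex and $s,m$ are real. Let $V_j(y,\mu)=V^z_I+\vs_jV_I^b/2$ be the first variation of the conjugate velocity of vortex $j$. Put $W_*=\Gamma/(2\pi ib)$, so that $|W_*|\simeq1$.

We differentiate $\sum_{j'\neq j}\Gamma_{j'}/(2\pi i(X_j-X_{j'}))$, where the periodic copies are summed symmetrically. For $j=(I,\vs)$ the result is
\begin{align*}
\frac{V_j}{W_*}=q_I-s_I+\vs m_I+b\sum_{n\neq0}\Big[&-\frac{\vs(z_I-z_{I-n})+\frac b2(q_I-q_{I-n})}{n^2}+\frac{m_{I-n}+\vs s_{I-n}}n\\
&+\frac{\vs(z_I-z_{I-n})+\frac b2(q_I+q_{I-n})}{(n+\vs b)^2}+\frac{m_{I-n}-\vs s_{I-n}}{n+\vs b}\Big].
\end{align*}
Expand in $b$ and pass to Fourier modes $e^{i\xi I}$ with $|\xi|\leq\pi$. In $V^b$ the kernel of $z_I-z_{I-n}$ is even in $n$, and the kernels of $q$ and $s$ are odd. Hence, with absolute constants,
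\begin{equation}\label{symbol}
\begin{aligned}
V^z/W_*&=q-s+O(a^2)(|\xi z|+|q|+|s|)+O(a)|m|,\\
V^b/W_*&=(2+O(a^2))m+6b^3\Lambda z-2b^3\Pi(q+s)+O(a^5|\xi|)(|\xi z|+|q|+|s|),
\end{aligned}
\end{equation}
where
\[
\Lambda=\sum_{n\ne0}\frac{1-\cos n\xi}{n^4}=\frac{\pi^2}6\xi^2+O(|\xi|^3),\qquad
\Pi=\sum_{n\neq0}\frac{e^{-in\xi}}{n^3}=-\frac{\pi^2}3i\xi+O(\xi^2).
\]
Note that $\Lambda\simeq\xi^2$ on all of $[-\pi,\pi]$.

With $\langle\xi\rangle=|\xi|+1/N$ and $\ell^2(\Z/N\Z)$ norms on the right, define
\[
\|y\|_E=\|\langle\xi\rangle z\|+\|q\|,\qquad\|y\|_*=\|z\|+\|\langle\xi\rangle^{-1}q\|,\qquad\|\mu\|_E=\|s\|+\|\langle\xi\rangle^{-1}m\| .
\]
Then $\|y\|_E\lsm\|y\|_*\leq N\|y\|_E$. The linearized motion is $\dot y=\cA_0y:=\overline{V(y,0)}$. By \eqref{symbol}, $\cA_0$ is bounded from the norm $E$ to the norm $*$.

\begin{lem}\label{lem:elliptic}
Let $a$ be small. On sequences $(z,q)$ of mean zero, the operator $\cA_0$ has an inverse that is bounded from $*$ to $E$. On the same sequences, $\pr_t-\cA_0$ has an inverse that is bounded from $L^2(\R;*)$ to $L^2(\R;E)$. The bounds do not depend on $N$.
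\end{lem}

\begin{proof}
Put $\pi_I=\overline{W_*q_I}$. Without the error terms in \eqref{symbol}, the inhomogeneous system is
\[
\dot z=\pi+f_1,\qquad\dot\pi=6|W_*|^2a^2e^{2\pi i/3}\Lambda z+f_2 .
\]
The coefficient is not a negative real number. At time frequency $\tau$, the determinant therefore has modulus comparable to $\tau^2+a^2\xi^2$, and
\[
a|\xi z|+|\pi|\leq C\big(|f_1|+|f_2|/(a|\xi|)\big).
\]
In these norms the omitted terms have operator norm $O(a)$. A Neumann series completes the proof. The stationary case is $\tau=0$.
\end{proof}

We fix $a$ so small that this lemma holds and that the $O(a^2)$ term in \eqref{emit} below is harmless. From now on constants may depend on $a$. Those implied by $\lsm$ in Sections~\ref{sec:form}, \ref{sec:energy} and~\ref{sec:verify} do not depend on $r$.

\subsection{The second variation of the energy}\label{sec:form}

Given a row and $\zeta=\sum\zeta_j$ with $\zeta_j\in L^2(D_j)$, define
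\[
Q(\zeta,\zeta')=\la^{-2}\int\zeta\zeta'-\int\zeta G_N\zeta',\qquad
U_j(\zeta)=\Gamma_j^{-1}\int\big(\zeta_j\nb^\perp\Psi+\om_j\nb^\perp G_N\zeta\big).
\]
Thus $U_j$ is the linearized velocity of the $j$th center of mass. There is a unique decomposition
\begin{equation}\label{decomp}
\zeta=Ty+\sum_j\mu_j\om_j/\Gamma_j+\eta,\qquad Ty=-\sum_jy_j\cdot\nb\om_j,
\end{equation}
in which each $\eta_j$ is orthogonal to the affine functions. We write $|\eta|=\la^{-1}\|\eta\|_{L^2}$.

We have $\nb\om_j=\la^21_{D_j}\nb\Psi$, and $\nb G_N$ is odd. It follows that
\begin{equation}\label{pair}
\begin{aligned}
-Q(Ty',\zeta)&=\sum_j\Gamma_j\,y_j'^\perp\cdot U_j(\zeta)\\
&=\sum_jy_j'\cdot\int\zeta_j\nb(\Psi_0+\Phi)+\sum_{j\neq k}(y'_j-y'_k)\cdot\int\zeta_j\nb G_N\om_k .
\end{aligned}
\end{equation}
The norms $E$ and $*$ are dual, up to constants, under the pairing $\sum_j\vs_jy_j'^\perp\cdot y_j$.

\begin{lem}\label{lem:form}
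For the perfect row and small $r$, uniformly in $N$,
\begin{align}
\|U(\zeta)-\overline{V(y,\mu)}\|_*&\lsm r^2(\|y\|_E+\|\mu\|_E+|\eta|),\label{Qa}\\
|Q(\eta',\zeta-\eta)|&\lsm r^2(\|y\|_E+\|\mu\|_E)|\eta'|,\label{Qb}\\
Q(\eta,\eta)&\simeq|\eta|^2.\label{Qc}
\end{align}
Here $\eta'$ is any function of the same type as $\eta$. When $\mu=0$, the same bounds hold for nearly perfect rows of small spacing $\ell=1/N$. For those rows $U(Ty)$ and $Q(Ty,Ty')$ differ from their perfect values by $O(\ell^\infty)$ in operator norm.
\end{lem}

\begin{proof}
The second equality in \eqref{pair} also holds for point vortices, with $\overline V$ in place of $U$ and with $\nb\Psi_0$ changed by $O(r^2)$. We compare the two formulas. In the contribution of $Ty$, symmetrize in $j,k$ so that only the differences $y_j-y_k$ appear. Let $d_{jk}$ be the distance from $X_j$ to $X_k$. We have $\|\eta_j\|_{L^1}\lsm|\eta_j|$, and $|\nb^nG_N|\lsm d_{jk}^{-n}$ on $B_j-B_k$ for $n\geq1$. Taylor expansion about the centers of mass bounds the difference by a constant times
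\[
r^2\Big|\sum_j\mu_jy_j'\Big|+r^2\sum_{j\neq k}|y'_j-y_k'|\Big(\frac{|\eta_j|+|\mu_j|}{d_{jk}^3}+\frac{|y_j-y_k|}{d_{jk}^4}\Big).
\]
The first sum equals $\Gamma\sum_I(bs_Iq'_I+2m_Iz'_I)$, so it is $\lsm\|\mu\|_E\|y'\|_E$. Over pairs whose indices $I$ differ by $n$, the $\ell^2$ norm of $y_j-y_k$ is $\lsm(1+|n|)\|y\|_E$. Since $\sum(1+|n|)^{-2}<\infty$, we obtain \eqref{Qa} by duality.

The part of \eqref{Qb} involving $y$ follows from \eqref{Qa} applied to $\eta'$. For the part involving $\mu$, observe that on $D_j$
\[
\la^{-2}\om_j-G_N\om_j=\Psi_0+\sum_{k\neq j}G_N\om_k+\text{const},
\]
and that $|\int\eta'_jG_N\om_k|\lsm r^2d_{jk}^{-2}|\eta'_j|$ for $k\neq j$.

For \eqref{Qc}, apply Lemma~\ref{lem:gap} to each core, which lies in a disc of radius $(1+o(1))r$. The remaining interactions are $O(r^4)|\eta|^2$. The assertions about nearly perfect rows follow from the same formulas.
\end{proof}

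Let $\cA y=U(Ty)$ for the perfect row. By \eqref{Qa}, $\cA-\cA_0$ is $O(r^2)$ from $E$ to $*$. Hence Lemma~\ref{lem:elliptic} holds for $\cA$ when $r$ is small. Using also the first line of \eqref{symbol} at $\xi=0$, we get
\begin{equation}\label{stat}
\|y\|_E\lsm\|\cA y\|_*\qquad\text{if }\textstyle\sum_Iz_I=0 .
\end{equation}

\begin{lem}\label{lem:S}
There is a linear map $S$ such that $y=Sf$ solves $N^{-1}\dot y=\cA y+f$ on $[0,1]$ and satisfies, for the perfect row,
\[
\|y\|_{L^2(0,1;E)}+N^{-1/2}\|y\|_{L^\infty(0,1;E)}\lsm\|f\|_{L^2(0,1;*)},\qquad Q(Ty(0),Ty(0))=0 .
\]
\end{lem}

\begin{proof}
The operator $\cA$ commutes with shifts in $I$, so we treat the constant and the mean zero parts of $f$ separately. On constant sequences, \eqref{pair} shows that $\cA y$ does not depend on $z$ and has no $q$ component. We solve with $y(0)=0$ by integrating twice, and the weight $\langle0\rangle=1/N$ gives the $L^2$ bound.

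For the mean zero part, extend $f$ by zero and solve on $\R$. The homogeneous equation conserves $Q(Ty,Ty)$, since $Q(T\cA y,Ty)=0$ by \eqref{pair}. This quantity is thus constant for $t\leq0$. It is also integrable, so it vanishes there.

The $L^\infty$ bound follows by interpolation from $\|\dot y\|_E\lsm N(\|y\|_E+\|f\|_*)$.
\end{proof}

\subsection{Rows with a prescribed far field}

For a vorticity $\om$ of integral zero on a cylinder of period $N$, put $\om^\sharp(k)=\int\om\,e^{-ikx}$. Here $x$ is the complex coordinate and $k\in(2\pi/N)\Z$. Expanding the cotangent shows that the conjugate velocity induced above and below the support of $\om$ is, respectively,
\begin{equation}\label{far}
-\frac1N\sum_{k>0}\om^\sharp(k)e^{ikx}\qquad\text{and}\qquad\frac1N\sum_{k>0}\om^\sharp(-k)e^{-ikx}.
\end{equation}
For the perfect row, $\om^\sharp(k)=0$ when $0<|k|<2\pi$. The next lemma says that the long waves on the two sides of a row can be prescribed independently.

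\begin{lem}\label{lem:steady}
For small $r$ there are $c_0\in(0,1/4)$ and $C$ with the following property. Let $\Phi$ be a continuous function on $\bigcup B_j$, and let numbers $e_k$ be given for $0<|k|\leq2\pi c_0$. Suppose that
\[
\delta:=\|\Phi\|_\infty+\max_k|e_k|\leq(2N)^{-C}.
\]
Then there are $\om$, $\kappa_j$ and $\chi\in\R^2$ such that $\int\om=0$, $\om^\sharp(k)=e_k$ and
\begin{equation}\label{mult}
\om_j=\vs_j\la^2\big(\vs_j(\Psi_0+\Phi+G_N\om)-\kappa_j-\chi\cdot(x-X_j)\big)_+1_{B_j}.
\end{equation}
They depend continuously on the data and are uniformly within $(2N)^C\delta$ of their perfect values.
\end{lem}

\begin{proof}
By \eqref{nem} and the contraction principle, it suffices to find a right inverse of the linearized problem with norm at most a power of $2N$. As before, the equation upgrades $L^2$ bounds to uniform bounds. We first prescribe the circulations instead of the $e_k$:
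\begin{equation}\label{lin}
\zeta_j=\la^21_{D_j}\big(G_N\zeta-\kappa'_j-\vs_j\chi\cdot(x-X_j)\big)+h_j,\quad\int\zeta_j=\mu_j,\quad\sum_j\vs_j\int(x-X_j)\zeta_j=h_0 .
\end{equation}
This system has Fredholm index zero. Outside the cores $\zeta=h$, and we move that part into the data. Decompose the remainder as in \eqref{decomp}.

Pairing the first equation with $Ty'$ for constant $y'$ bounds $\chi$ by the data, in view of \eqref{pair}. Pairing with a general $Ty'$ then bounds $\|U(\zeta)\|_*$. Pairing with $\eta$ and using \eqref{Qb}, \eqref{Qc} gives $|\eta|\lsm r^2\|y\|_E$ up to the data. Now \eqref{Qa} and \eqref{stat} bound $y$ and $\eta$, and the equation bounds the $\kappa_j'$. Thus \eqref{lin} is uniquely solvable, with polynomial bounds.

It remains to adjust $\zeta^\sharp$ by solutions with $h=h_0=0$ and $\sum\mu_j=0$. For these, $\chi=0$ and $U(\zeta)=0$. Choose real sequences $s,M$ with frequencies in $0<|\xi|\leq2\pi c_0$, and define the real sequence $m$ by $m=\frac{\pi^2}2a^3i\xi M$. By shift invariance, different pairs of frequencies $\pm\xi$ do not interact.

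Since $b^3=ia^3$, equations \eqref{symbol} and \eqref{Qa} give the following relations between Fourier coefficients:
\[
q=s+\dots,\qquad M+\xi z+\tfrac{2i}3(q+s)=\dots .
\]
The omitted terms have relative size $O(a^2)+O_a(c_0+r^2)$. Taylor expansion of $e^{-i\xi x}$ about each $x=I$ gives
\begin{equation}\label{emit}
\frac{\zeta^\sharp(\xi)}{-i\xi b\Gamma N}=s+q-i\xi z+\frac{2im}{b\xi}+\dots=\frac23s+iM+\big(O(a^2)+O_a(c_0+r^2)\big)(|s|+|M|).
\end{equation}
Every complex sequence with these frequencies has the form $\frac23s+iM$. If $a$ is small, and then $c_0$ and $r$ are small, we can therefore prescribe $\zeta^\sharp(\xi)$ and $\zeta^\sharp(-\xi)$ independently.
\end{proof}

If $\Phi$ is harmonic, multiplying the gradient of the expression in parentheses in \eqref{mult} by $|\om_j|$, integrating and summing gives
\begin{equation}\label{force}
\chi\sum_j|\Gamma_j|=\int\om\nb\Phi .
\end{equation}
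So \eqref{mult} defines a row whenever the external field exerts no net force.

\subsection{Constructing the shields}

We now prove part (i) of the Main Lemma, working on the cylinder of period $\ell$. Put $k_p=2\pi/\ell_{(p)}$. For $1\leq p\leq P$ and $0<k\leq c_0k_p$ we impose
\begin{equation}\label{shield}
\sum_{-p<p'\leq p}(\om^{p'})^\sharp(k)=0,\qquad\qquad(\om^p)^\sharp(-k)=0\quad\text{if }k\neq k_{p-1}.
\end{equation}
We also impose the mirror conditions, in which the signs of $k$ and of all row indices are reversed. Thus a shield cancels the long waves that come from inside, and it sends only one long wave back. We will use that wave to balance forces.

Let $\mathcal K$ be the set of tuples $(\om^p)_{|p|\leq P}$ that obey these linear conditions and the following ones. Each $\om^p$ has integral zero and is supported in its discs $B_j$. In row units, its $L^2$ distance from the perfect row is at most a small fixed constant. The set $\mathcal K$ is closed and convex.

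\medskip\noindent\emph{The incident fields.} For a tuple in $\mathcal K$, we claim that the velocity induced on the zone of row $p$ by all other rows is $O(\ell_{(p)}^\infty)$, together with its gradient.

Take $p\geq0$. By \eqref{far}, the $k$th harmonic of a row has size $\lsm e^{-kd/2}$ at a point outside its zone at distance $d$ from its line. A row $p'\neq p$ with $|p'|\geq p$ sends toward row $p$ only harmonics $k\geq k_{|p'|-1}$. These travel a distance at least $\ell_{(|p'|-1)}^{1/8}$. The rows with $|p'|<p$ together send only harmonics $k\geq k_{\max(p-2,0)}$, and these travel a distance at least $\ell_{(p-1)}^{1/8}$. Since $\ell_{(p+1)}=\ell_{(p)}^2$, summation proves the claim, uniformly in $P$. The same argument shows that the total induced velocity is $O(\ell_{(P)}^\infty)$ on $|x_2|\geq4\ell^{1/8}$.

\medskip\noindent\emph{The forces.} Let $p\geq1$. By \eqref{far}, the force between the rows $p'<p$ and the rows $p'\geq p$ is a multiple of
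\[
\sum_{k>0}A_kA'_k,\qquad A_k=\sum_{p'<p}(\om^{p'})^\sharp(k),\qquad A'_k=\sum_{p'\geq p}(\om^{p'})^\sharp(-k).
\]
Among the $k\leq c_0k_p$ only $k=k_{p-1}$ contributes, and there $A_k'=(\om^p)^\sharp(-k)$. For this $k$, the row $p-1$ dominates $A_k$, and property 3 of Proposition~\ref{prop:perfect} gives $|A_k|\gtrsim\ell e^{kH_{p-1}}$. The force therefore vanishes exactly when
\begin{equation}\label{balance}
(\om^p)^\sharp(-k_{p-1})=-A_{k_{p-1}}^{-1}\sum_{k>c_0k_p}A_kA_k' .
\end{equation}
At most $O(\log k)$ rows contribute to a given harmonic. After centering at height $H_p$, the right side of \eqref{balance} is thus bounded by
\[
C\exp\big((2k_{p-1}-c_0k_p/2)\,\ell_{(p-1)}^{1/8}\big)=O(\ell_{(p)}^\infty).
\]

\medskip\noindent\emph{The fixed point.} Given a tuple in $\mathcal K$, construct a new one by Lemma~\ref{lem:steady}, in the order $p=0,\pm1,\pm2,\dots$. The external field, normalized to vanish at a point of the row, and the right side of \eqref{balance} are computed from the old tuple. The other numbers $e_k$ are dictated by \eqref{shield} and the new rows already constructed. The row $p=0$ has $N=1$, so it has no prescribed harmonics.

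All data for row $p$ are $O(\ell_{(p)}^\infty)$, and its $N$ is at most $1/\ell_{(p)}$. For small $\ell$ the lemma applies and the new tuple lies in $\mathcal K$. The same procedure with zero external fields and zero in \eqref{balance} shows that $\mathcal K$ is nonempty. The map is continuous, and by \eqref{mult} its values are uniformly Lipschitz functions. Schauder's theorem gives a fixed point.

At the fixed point, the force across every gap between consecutive rows vanishes. Hence so does the force on each row, and $\chi=0$ by \eqref{force}. Finally, we cut off the induced stream function to its limiting constants on $4\ell^{1/8}\leq|x_2|\leq5\ell^{1/8}$. This produces a block.

\subsection{Estimating the viscous solution}\label{sec:energy}

We turn to part (ii). We write $A\preceq B$ if $A\leq C\ell_*^{-C}B$, where $C$ may depend on $r$ but not on $K$. The number of cores is $\preceq1$. For small $\ell_*$, the terms that are $O(\ell_*^\infty)$ are at most $\nu^2$.

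Denote the core vorticities of the front by $\bar\om_j$, and now let $X_j$ be their centers of mass. Compose each $\varphi_j$ with a smooth nondecreasing function that equals the identity on a neighborhood of $[0,\infty)$, chosen so that the result is a negative constant near $\pr B_j$. Extend it by this constant to the torus, and call it $\varphi_j$ again. Both $\varphi_j$ and $\bar\om_j$ are transported by $\bar v$.

Given $y^0=(y_j^0)$ with $|y^0|\leq\nu^{1/2}$, let $\om_j(0)$ be the translate of $\bar\om_j(0)$ by $y_j^0$, in row units. Let $v$ be the Navier--Stokes solution with initial vorticity $\sum\om_j(0)$ and with the same mean as $\bar v$. Its vorticity is $\sum\om_j$, where
\[
\pr_t\om_j+v\cdot\nb\om_j=\nu\Delta\om_j .
\]
Each $\om_j$ keeps its sign, its integral and its $L^\infty$ bound. Set
\[
\zeta_j=\om_j-\bar\om_j,\qquad w=v-\bar v,\qquad Z^2=\sum_j\Big(\|\zeta_j\|_{L^2}^2+\int(\varphi_j)_-|\om_j|\Big).
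\]
Throughout this subsection we assume that
\begin{equation}\label{boot}
Z\leq\nu^{2/3}\quad\text{on }[0,t_1],\qquad t_1\leq1.
\end{equation}

\medskip\noindent\emph{Reduction to the cores.} We have $w=\nb^\perp G_\T\sum\zeta_j+O(\nu^2)$. Interpolating between $L^2$ and $L^\infty$ to bound $\zeta_j$ in $L^{12/5}$, we find
\begin{equation}\label{w}
\|w\|_{H^1}\preceq\nu^{2/3},\qquad\|w\|_{L^\infty}\preceq\nu^{5/9}.
\end{equation}
The same bounds hold for the velocity induced by each $\zeta_j$. Outside $D_j$ we have $\zeta_j=\om_j$. Splitting this region at $\varphi_j=-\nu^{4/9}$ gives
\begin{equation}\label{out}
\|\zeta_j\|_{L^1(D_j^c)}\preceq\nu^{2/9}Z+\nu^{-4/9}Z^2\preceq\nu^{8/9}.
\end{equation}

Fix a row $R$ and put $N=1/\ell_R$. We work in its moving frame and in row units, except that $t$ remains the time on the torus. A left-moving row is first reflected. Define
\[
y_j=\Gamma_j^{-1}\int\varpi_j\om_j ,
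\]
where $\varpi_j$ is a smooth function equal to $x-X_j$ on $B_j$. Then $y(0)=y^0$.

Let $\eta$ be the last term in the decomposition \eqref{decomp} of $\sum_{j\in R}\zeta_j1_{D_j}$. Put
\[
\zeta=\sum_{j\in R}\zeta_j,\qquad\bar\om=\sum_{j\in R}\bar\om_j,\qquad\zeta^\flat=Ty+\eta,\qquad E_R=\|y\|_E+|\eta|.
\]
By \eqref{out}, the difference $\zeta-\zeta^\flat$ is $\preceq\nu^{8/9}$ in $L^1$, and also in $L^2$ of the cores. Since $G_\T$ maps $L^2$ to $L^\infty$,
\begin{equation}\label{rest}
\|\nb G_\T(\zeta-\zeta^\flat)\|_{L^2}\preceq(\nu^{8/9}\nu^{2/3})^{1/2}=\nu^{7/9}.
\end{equation}
Below, $\mathsf e$ denotes any quantity that is $\preceq\nu^{13/9}$.

\medskip\noindent\emph{The coupling between rows.} Let $k$ be a function whose $C^2$ norm near the row, measured in torus units, is at most one. The two circulations of each dipole cancel up to $O(\ell_R^\infty)$, so
\begin{equation}\label{test}
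\Big|\int k\,\zeta^\flat\Big|\lsm\sum_I\big(N^{-1}|q_I|+N^{-2}|z_I|\big)+N^{-2}\sum_j|\eta_j|\lsm N^{-1/2}E_R .
\end{equation}
The Green functions of the torus and of the cylinder differ by a smooth function. By \eqref{test}, exchanging them changes $Q$ by $O(1/N)$ relative to the norm $\|y\|_E+|\eta|$. By duality, it changes $U(\zeta^\flat)$ by $O(E_R/N)$ in the norm $*$.

Let $W$ be the velocity induced by the functions $\zeta^\flat$ of all the other rows. We apply \eqref{test} to a row $R'$, with $k$ a first or second derivative of $G_\T$. At distance $\ell_{R'}^{1/8}$ these have $C^2$ norm $\lsm\ell_{R'}^{-1/2}$. Returning to torus units contributes a factor $\ell_{R'}$. Hence, near $R$ and in torus units,
\begin{equation}\label{Y}
\|W\|_{C^1}\lsm Y:=\sum_{R'}\ell_{R'}E_{R'} .
\end{equation}
Write $-W\cdot\nb\bar\om=Ty^W+\eta^W$, so that $y_j^W=\Gamma_j^{-1}\int W\bar\om_j$. In row units $|\nb W|\lsm Y/N$, and therefore
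\begin{equation}\label{yW}
\|y^W\|_E+|\eta^W|\lsm N^{-1/2}Y,\qquad\|y^W\|_*\lsm N^{1/2}Y .
\end{equation}

\medskip\noindent\emph{The positions.} Define $f$ by $N^{-1}\dot y=\cA y+f$. Differentiate the definition of $y_j$ and use \eqref{w}--\eqref{rest}. We find that $N^{-1}\dot y=U(\zeta^\flat)+y^W$, up to the exchange of Green functions and an error $\preceq\nu^{7/9}$. Lemma~\ref{lem:form} then gives
\begin{equation}\label{f}
\|f\|_*\lsm(r^2+N^{-1})E_R+N^{1/2}Y+\mathsf e^{1/2}.
\end{equation}

\medskip\noindent\emph{The shapes.} Put $\psi=G_\T\zeta$ and
\[
F=\sum_{j\in R}\Big(\frac1{2\la^2}\int\zeta_j^2+\int(\varphi_j)_-|\om_j|\Big)-\frac12\int\zeta\psi .
\]
The preceding bounds show that
\begin{equation}\label{F}
F=\frac12Q(\zeta^\flat,\zeta^\flat)+\sum_{j\in R}\int_{D_j^c}\Big(\frac{\om_j^2}{2\la^2}+(\varphi_j)_-|\om_j|\Big)+O(E_R^2/N)+O(\mathsf e).
\end{equation}

\begin{lem}\label{lem:dF}
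Under \eqref{boot} we have $\dot F\lsm N^{1/2}YE_R+\mathsf e$.
\end{lem}

\begin{proof}
In the moving frame, the inviscid terms in $N^{-1}\dot F$ are
\[
-\sum_j\int_{D_j}\zeta_j\,w\cdot\nb\Psi+\sum_j\int|\om_j|\,w\cdot\nb(\varphi_j)_--\int\zeta\,v\cdot\nb\psi-\int\bar\om\,w\cdot\nb\psi .
\]
By \eqref{w} and \eqref{out}, the second term is $O(\mathsf e)$ and the third equals $\sum_j\int_{D_j}\zeta_j\nb^\perp\psi\cdot\nb\Psi+O(\mathsf e)$. The row's own contribution $\nb^\perp\psi$ to $w$ therefore cancels between the first and third terms. It also drops out of the fourth. By \eqref{rest}, what remains is
\[
-\int\zeta^\flat\,W\cdot\nb\Psi-\int\bar\om\,W\cdot\nb G_\T\zeta^\flat+O(\mathsf e).
\]
Up to the exchange of Green functions, the main part is $Q(Ty^W+\eta^W,\zeta^\flat)$. By Lemma~\ref{lem:form} and \eqref{yW}, it is $O(N^{-1/2}YE_R)$.

The functions $\nb\bar\om_j$ and $\nb(\varphi_j)_-$ have disjoint supports up to a null set. The viscous terms are therefore $N\nu$ times
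\[
\sum_j\Big(-\la^{-2}\|\nb\zeta_j\|_{L^2}^2-\vs_j\int\nb\zeta_j\cdot\nb|\varphi_j|\Big)+\int(\bar\om+\zeta)\zeta .
\]
Now $\Delta|\varphi_j|$ is the sum of a bounded function and a bounded density on $\pr D_j$. The trace inequality gives
\[
\Big|\int\nb\zeta_j\cdot\nb|\varphi_j|\Big|\preceq\|\zeta_j\|_{L^2}+\|\zeta_j\|_{L^2}^{1/2}\|\nb\zeta_j\|_{L^2}^{1/2}.
\]
By Young's inequality, the viscous terms are bounded above by a quantity $\preceq\nu Z^{2/3}\leq\nu^{13/9}$.
\end{proof}

\subsection{Choosing the data and concluding the Main Lemma}\label{sec:verify}

Consider the following equations for $y^0$, one for each row:
\begin{equation}\label{select}
y^0=\big(S[1_{[0,t_1]}f]\big)(0).
\end{equation}

\begin{lem}\label{lem:apriori}
If \eqref{boot} and \eqref{select} hold, then $Z^2\preceq\nu^{13/9}$ on $[0,t_1]$.
\end{lem}

\begin{proof}
By uniqueness for linear differential equations, $y=S[1_{[0,t_1]}f]$ on $[0,t_1]$. Let $\|\cdot\|$ denote the $L^2$ norm over $[0,t_1]$, where $f$ is measured in the norm $*$.

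At time zero each $\om_j$ is a translate of $\bar\om_j$, and $|y^0|\preceq\nu^{2/3}$. By \eqref{nem}, both $|\eta|^2$ and the integrals over $D_j^c$ in \eqref{F} are then $\preceq|y^0|^3$. Lemma~\ref{lem:S} yields
\[
F(0)\lsm N^{-1}\|y^0\|_E^2+\mathsf e\lsm\|f\|^2+\mathsf e .
\]
With Lemma~\ref{lem:dF} we obtain
\begin{equation}\label{supF}
\sup_{[0,t_1]}F\lsm\|f\|^2+N^{1/2}\|Y\|\,\|E_R\|+\mathsf e .
\end{equation}
By \eqref{F} and Lemma~\ref{lem:form}, $|\eta|^2\leq C(F+C\|y\|_E^2+\mathsf e)$. We integrate this in time and use Lemma~\ref{lem:S}, \eqref{f} and \eqref{supF}:
\[
\|E_R\|^2\lsm(r^2+N^{-1})^2\|E_R\|^2+N\|Y\|^2+N^{1/2}\|Y\|\,\|E_R\|+\mathsf e .
\]
We now fix $r$ small and then $\ep_0$ small. The first term is absorbed, and
\[
\|E_R\|\lsm\ell_R^{-1/2}\|Y\|+\mathsf e^{1/2}.
\]
Multiply by $\ell_R$ and sum over the rows. The definition \eqref{Y} gives $\|Y\|\lsm\ep_0\|Y\|+\mathsf e^{1/2}$.

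Thus $\|Y\|$, $\|E_R\|$ and $\|f\|$ are all $\preceq\nu^{13/18}$. Lemma~\ref{lem:S} and \eqref{supF} now bound $\|y\|_E^2$ and $F$ by $\mathsf e$ at every time. By \eqref{F} and \eqref{Qc}, the same is true of $Z^2$.
\end{proof}

Let $\mathcal O$ be the set of pairs $(t_1,y^0)$ with $0\leq t_1\leq1$, $|y^0|<\nu^{1/2}$ and $\max_{[0,t_1]}Z<\nu^{2/3}$. It is bounded and relatively open. Both sides of \eqref{select} are continuous on $\overline{\mathcal O}$, by continuous dependence for the two-dimensional Navier--Stokes equations.

Since $13/9>4/3$, Lemma~\ref{lem:apriori} shows for large $K$ that every solution of \eqref{select} in $\overline{\mathcal O}$ lies in $\mathcal O$. The Brouwer degree of \eqref{select} on the slices of $\mathcal O$ is therefore independent of $t_1$. At $t_1=0$ the equation reads $y^0=0$, and the degree is one. Hence there is a solution with $t_1=1$. For it, \eqref{w} implies \eqref{shadow} when $K$ is large. This completes the proof of Lemma~\ref{lem:main}.

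\section{A Limit on the Exponent}\label{sec:obstruction}

A field $u=(v,\theta)(t,x_1,x_2)$ solves \eqref{NS} exactly when $v$ solves the two-dimensional equations and
\begin{equation}\label{AD}
\pr_t\theta+v\cdot\nb\theta=\nu\Delta\theta .
\end{equation}
With a force, such flows come arbitrarily close to Onsager's exponent in time-integrated norms \cite{BCCDS}. The next proposition shows that Conjecture~\ref{conj} itself requires flows that depend on all three coordinates. The proof adapts the enstrophy argument of \cite{CLNS}.

\begin{prop}\label{prop:obstruction}
Let a family of smooth, $x_3$-independent solutions of \eqref{NS} on $[0,1]\times\T^3$ be bounded in $L^\infty_tB^s_{3,\infty}$, where $2-\sqrt3<s<1$. Then it has no anomalous dissipation.
\end{prop}

\begin{proof}
Let $\om=\operatorname{curl}v$, $X=\|\om\|_{L^3}$ and $f=|\om|^{1/2}\om$. Since $|\delta_h\om|^3\lsm|\delta_hf|^2$, mollification at scale $\rho$ gives
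\[
X\lsm\rho^{s-1}+(\rho\|\nb f\|_{L^2})^{2/3}.
\]
When $X$ is large, it follows that $-\frac d{dt}X^3\simeq\nu\|\nb f\|_{L^2}^2\gtrsim\nu X^{3+2/(1-s)}$. Thus $\|\nb v(t)\|_{L^3}\lsm(\nu t)^{-(1-s)/2}$, and the dissipation of $v$ is $O(\nu^s)$.

Now mollify \eqref{AD} at scale $\rho$, as in \cite{CET}. The commutator satisfies $\|(v\theta)_\rho-v_\rho\theta_\rho\|_{L^{3/2}}\lsm\rho^{1+s}\|\nb v\|_{L^3}$. The energy lost by $\theta$ is therefore at most a constant times
\[
\rho^{2s}\nu^{-(1-s)/2}+\nu\rho^{2s-2}.
\]
With $\rho^2=\nu^{(3-s)/2}$ this is $O(\nu^{(4s-s^2-1)/2})$, which tends to zero.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proofMT}

The numbers $a,r$ are now fixed. We also fix an integer $K\geq K_0$, large compared with the exponent $C$ in Section~\ref{sec:approx}. Constants and the exponents $\gamma$ may depend on $a,r,K$.

\subsection{The delay caused by a block}

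In the frame of a block, label the streamlines by $\alpha=-\Psi\bmod1$. For a row $R$, let $\cV_R$ be the set of labels of the $2/\ell_R$ saddles in its zone. Put
\[
d_R(\alpha)=\min\big(\tfrac12,\ \operatorname{dist}(\alpha,\cV_R)/\ell_R\big),\qquad\text{so that}\qquad|\{d_R\leq d\}|\lsm d .
\]
Each label occurs once on the lower boundary of the zone and once on the upper boundary. The boundaries of the cores are closed streamlines. Hence the streamline that enters with a label $\alpha\notin\cV_R$ crosses the zone. The union of these streamlines is open and closed in $\{\alpha\notin\cV_R\}$.

For a point $x$ on a crossing streamline, let $\tau_R(x)=\int(1-\bar v_2)\,dt$. The integral is over the part of the trajectory that precedes $x$ and lies in the zone. Let $g_R(\alpha)$ be its final value. The \emph{delay} of the block is the $\ell$-periodic function $g=\sum_Rg_R$.

\begin{lem}\label{lem:delay}
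We have $|\tau_R|\lsm\ell_R\log(1/d_R)$ and $|\nb\tau_R|\lsm1/d_R$. Moreover,
\begin{equation}\label{greg}
\|g\|_{L^2}\lsm\ell,\qquad\int_\T|\delta_hg|^{1/2}d\alpha\lsm|h|^{1/2}\log(2+1/|h|).
\end{equation}
Let $M\gtrsim1$ and $e^{iMg/\ell}=\sum_nc_ne^{2\pi in\alpha/\ell}$. Then every set $\mathcal I$ of consecutive integers satisfies
\begin{equation}\label{spread}
\sum_{n\in\mathcal I}|c_n|^2\lsm(\#\mathcal I/M)^\gamma+\ell+M\ell .
\end{equation}
If the block has no shields, the last term can be replaced by $M\cdot O(\ell^\infty)$.
\end{lem}

\begin{proof}
We use row units for the first two bounds. For $|x_2|\geq1$, the functions $1-\bar v_2$ and $\nb^2\Psi$ decay exponentially, up to $O(\ell_R^\infty)$. That region contributes $O(1)$.

For $|x_2|\leq1$, the streamline stays in a bounded region, because $\Psi-\Psi_0$ has bounded oscillation. It keeps a distance $\gtrsim d_R^{1/2}$ from the saddles. At distance $\simeq\rho$ from a saddle we have $|\nb\Psi|\simeq\rho$. There the level set is a graph on balls of radius comparable to $\rho$, so it has length $O(\rho)$. Summing over dyadic $\rho$ gives
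\[
\int dt\lsm\log(1/d_R),\qquad\int|\nb\Psi|^{-2}dt\lsm1/d_R .
\]
Put $\mathbf n=\nb\Psi/|\nb\Psi|^2$. Up to a bounded term from the lower boundary, $\mathbf n\cdot\nb\tau_R=\int\operatorname{div}((1-\bar v_2)\mathbf n)\,dt$. The derivative along the streamline is $(1-\bar v_2)/|\nb\Psi|$. This proves the first two bounds, and with them the first part of \eqref{greg}.

For the second part we show that $\int|\delta_hg_R|^{1/2}\lsm\min(|h|,\ell_R)^{1/2}$, and then sum over the rows. The bound by $\ell_R^{1/2}$ is immediate. Where $d_R\geq2|h|/\ell_R$ we use $|\delta_hg_R|\lsm|h|/d_R$. The complement has measure $\lsm|h|/\ell_R$, and there we use the Cauchy--Schwarz inequality and $\|g_R\|_{L^1}\lsm\ell_R$.

To prove \eqref{spread}, let $g_0$ be the delay of the perfect row on the whole cylinder of period one. It is analytic except at the finitely many labels whose incoming streamline ends at a saddle. At least one such label exists, since otherwise the crossing streamlines would fill an open and closed subset of the cylinder.

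By the analytic Morse lemma, on each side of such a label $\alpha_0$ we have
\[
g_0=-A_1(\alpha)\log|\alpha-\alpha_0|+A_2(\alpha),
\]
with $A_1,A_2$ analytic and $A_1(\alpha_0)>0$. So $g_0''\to\infty$ at these labels, and $g_0''$ has finitely many zeros, each of finite order.

Outside a set of measure $O(d^\gamma)$, we therefore have $|g_0''|\geq d$ on a bounded number of intervals. By van der Corput's second derivative test, the restriction of $e^{iMg_0}$ to these intervals has Fourier coefficients $O((Md)^{-1/2})$. For $g_0$, the sum in \eqref{spread} is thus $\lsm\#\mathcal I/(Md)+d^\gamma$, and we take $d=(\#\mathcal I/M)^{1/2}$.

It remains to compare $g$ with $g_0$. On $\{d_R\geq\ell\}$ the delay of the middle row agrees with a translate of $\ell g_0(\cdot/\ell)$ up to $O(\ell^\infty)$. This follows from Definition~\ref{def:block} and Gronwall's inequality, since the time spent near the row is $O(\log(1/\ell))$ in row units. The shields contribute $O(\ell^2)$ to $g$ in $L^1$. Parseval's identity gives the last two terms in \eqref{spread}.
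\end{proof}

\subsection{The front and the ideal scalar}

Let $N_1$ be a large power of two. Let $B_n$ be the largest power of two not exceeding $N_n^{1/1000}$, and put
\[
N_{n+1}=N_nB_n/2,\qquad\ell_n=1/N_n .
\]
Given a small $\nu$, choose $n_*$ so that $\ell_*:=\ell_{n_*}$ satisfies $\ell_*^{2K}\leq\nu\leq\ell_*^K$. Note that $n\lsm\log\log N_n$.

A \emph{stack} of height $A$ consists of $A$ adjacent copies of one moving block, offset in $x_1$ so that each streamline has the same label in all of them. Its delay is $Ag$. We build a front upward from $x_2=0$, in levels $n=1,\dots,n_*$.

\begin{itemize}
\item Level $n$ has four stacks of spacing $\ell_n$, with heights $B_n^2,B_n^2,B_n^4,B_n^4$. They move alternately to the right and to the left.
\item The last level continues this alternation with $3000K$ more stacks of height $B_{n_*}^4$.
\item Below each stack of level $n$ is an empty \emph{buffer} of width $\ell_n^{1/8}$. One more buffer, of width $\ell_*^{1/8}$, lies above the last stack.
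\item In the last level, the buffer below each stack is preceded by an empty \emph{gap} of width $L=\ell_*^{1/16}$.
\end{itemize}

The levels from $n$ onward have total width $\lsm\ell_n^{1/16}$. The width and the weight of the front tend to zero as $N_1\to\infty$, uniformly in $\nu$. We translate the stacks in $x_1$ by independent, uniformly distributed phases. The Main Lemma applies to every choice of these phases.

Outside the stacks, the quantities
\[
\alpha=x_1-c(t-x_2),\qquad\beta=x_1+c(t-x_2)
\]
are constant along trajectories. Any function $\Theta(\alpha,\beta)$ on $\T^2$ is therefore a transported scalar there. Below the front we take
\[
\Theta_{\rm in}=e^{2\pi iN_1(\alpha+\beta)}=e^{4\pi iN_1x_1}.
\]
Along a trajectory, $t-x_2$ increases by the delay. Up to a fixed translation of $\T^2$, a right-moving stack with phase $\phi$ thus acts by the shear
\begin{equation}\label{shear}
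\Theta(\alpha,\beta)\ \longmapsto\ \Theta\big(\alpha,\ \beta-2cAg(\alpha-\phi)\big).
\end{equation}
A left-moving stack acts by the mirror image of this map, which shears $\alpha$ according to $\beta$.

In a gap we use the bounded, time-periodic solution of $(\pr_t+\pr_2)\theta=\nu\Delta\theta$ in the half-space above its lower edge. By the maximum principle this does not increase the supremum norm. The mode $e^{i(k_0t+k_1x_1)}$ is multiplied across the gap by $e^{L\mu}$, where
\[
\mu=\frac{1-\sqrt{1+4i\nu k_0+4\nu^2k_1^2}}{2\nu},\qquad|\mu|\lsm|k|,\qquad-\operatorname{Re}\mu\gtrsim\min\big(\nu|k|^2,(|k|/\nu)^{1/2}\big).
\]
So a gap acts on $\Theta$ as a Fourier multiplier of modulus at most one. It maps $L^2$ to $H^1$ with norm $\lsm(\nu L)^{-1/2}$.

These rules define a function $\Theta$ at the entrance of every stack, and a function $\Theta_{\rm out}$ above the front. The \emph{ideal scalar} $\bar\theta$ on $\R\times\T\times\R$ is obtained by transporting these functions. We set it equal to zero on streamlines that do not cross their stack, and also throughout the last level.

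In a stack, area is $d\alpha$ times travel time. Let $f$ be any function on $\T^2$, transported into the stack from its entrance. At each fixed time,
\begin{equation}\label{area}
\int_{\text{crossing streamlines}}|f|\,dx\lsm\int_{\T^2}(1+A|g|)\,|f|\,d\alpha\,d\beta\lsm\|f\|_{L^2(\T^2)},
\end{equation}
because $A\|g\|_{L^2}\lsm1$. The same bound holds in any empty strip of bounded width.

\subsection{The cascade of frequencies}

Averaging \eqref{shear} over $\phi$ removes all cross terms between Fourier modes. Hence $\E|\hat\Theta(k)|^2$ evolves through the stacks as the law of a Markov chain on $\Z^2$. At each stack one component of $k$, the \emph{driver}, stays fixed. The other jumps by a multiple of $N=N_n$, with probabilities given by the numbers $|c_j|^2$ of Lemma~\ref{lem:delay}, or by their reflection. The transition matrices are doubly stochastic.

We write $|k|$ for the maximum norm and $B=B_n$. We kill the chain when it reaches a gap with $|k|>1/\nu$. The gap reduces the energy of those modes by a factor smaller than $\nu^2$. Up to an error of total mass $O(\nu^2)$, the expected spectrum is then dominated by the law of the surviving chain.

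Put $M=A|\text{driver}|/N$, which is comparable to the parameter in Lemma~\ref{lem:delay}. The jumps have the following properties.
\begin{enumerate}
\item[(P1)] A nonzero jump has probability $\lsm M^2$.
\item[(P2)] A jump larger than $x$ has probability $\lsm(A|k|/x)^{1/2}\log(2+x)$.
\item[(P3)] Suppose $M\geq1$, and suppose either that $M\leq B^{20}$ or that the chain is alive in the last level. Then any $J$ consecutive possible values have probability $\lsm(J/M)^\gamma+1/B$.
\end{enumerate}
Property (P1) follows from the first bound in \eqref{greg}. Property (P2) follows from the second, since the energy of a function $f$ above frequency $x$ is $\lsm\sup_{|h|\leq1/x}\|\delta_hf\|_{L^2}^2$. Property (P3) is \eqref{spread}; recall that the last level has no shields.

Call $k$ \emph{low} at level $n$ if $|k|<N/B$. Call an event \emph{rare} if its probability is $\lsm B^{-\gamma}$.

\begin{lem}\label{lem:level}
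Suppose that the chain enters a level in a state $k$ that is not low. After any given number $j\geq4$ of the stacks of this level, it is rare that the chain is alive and in the box $|k'|<N/2$.
\end{lem}

\begin{proof}
The box contains at most one $k'$ congruent to $k$ modulo $N$. The probability of going from $k$ to $k'$ equals the probability that the reversed chain, which uses the transposed matrices, goes from $k'$ to $k$. The reversed chain also obeys (P1)--(P3).

By (P2), apart from a rare event, each stack multiplies $\max(|k|,N)$ by at most $2B^5$. In a level of four stacks we may thus assume that $M\leq B^{20}$ throughout. Suppose that $M\geq B$ at some step. By (P3), the conditional law after that step is $\lsm B^{-\gamma}$ at every point. Later steps cannot increase this maximum, so ending at $k$ is then rare.

If $|k'|\geq N/B^3$, one component of $k'$ has at least this size. It can never become smaller, since it is the least element of its residue class in absolute value. It drives one of the first two reversed steps, where $A=B^4$. At that step $M\geq B$.

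If $|k'|<N/B^3$, consider the last two reversed steps, where $A=B^2$. At each of them there are two possibilities. Either the driver has size at least $N/2$, and then $M\geq B$. Or it equals the corresponding component of $k'$, and then $M\leq1/B$, so that a jump is rare by (P1). If the second possibility occurs at both steps and there is no jump, the final state is $k'$. But $k'$ is low and $k$ is not.
\end{proof}

Let $P_{>R}$ be the Fourier projection to $|k|>R$.

\begin{lem}\label{lem:spectrum}
We have $\E\|\Theta_{\rm out}\|_{L^2}^2\lsm B_1^{-\gamma}$, and $\E\|P_{>N_n}\Theta_{\rm out}\|_{L^2}^2\lsm B_n^{-\gamma}$ for $n\leq n_*-10$. At the entrance of a stack of level $n<n_*$,
\[
\E\|P_{>R}\Theta\|_{L^2}^2\lsm N_n^7R^{-1/8}\qquad\text{for all }R\geq1 .
\]
\end{lem}

\begin{proof}
A state that is low at level $n+1$ has $|k|<N_n/2$. By Lemma~\ref{lem:level}, it is rare to be not low at level $n$ and low at level $n+1$.

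Suppose the chain enters the last level in a state that is not low. We apply Lemma~\ref{lem:level} with $j=4$ and $j=5$, and we discard rare events. If the chain survives, then either the fifth or the sixth stack has a driver of size at least $N/2$. By (P3), a stack of height $B^4$ with such a driver makes the other component at least $B$ times as large as the driver. That component drives the next stack. Since $\nu\geq N^{-2K}$, the frequency exceeds $1/\nu$ before the level ends, and the chain is killed.

The initial state is not low. Summing the probabilities of the rare events gives the first bound.

For the second bound, discard the rare events at all levels from $n$ onward. A surviving chain is then low at the start of each of these levels. Two consecutive such states are congruent and lie in the same box, so they are equal. Thus the chain enters the last level with $|k|<N_n\leq N_{n_*}/B_{n_*}^5$. By (P1), it is rare that it moves again.

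For the third bound we may assume $R\geq N_n$. By (P2), one stack multiplies $\E\min(|k|,R)^{1/4}$ by at most $CA^{1/4}\log R$. The initial value $N_1^{1/4}$ and the factors $A^{1/4}$ up to level $n$ have product at most $N_n^7$. Also $(C\log R)^{4n}\lsm R^{1/8}$, because $n\lsm\log\log R$. Markov's inequality finishes the proof.
\end{proof}

Consider the random variable
\[
B_1^{\gamma/2}\|\Theta_{\rm out}\|_{L^2}^2+\sum_{n\leq n_*-10}B_n^{\gamma/2}\|P_{>N_n}\Theta_{\rm out}\|_{L^2}^2+\sum N_n^{-8}R^{1/16}\|P_{>R}\Theta\|_{L^2}^2 ,
\]
where the last sum is over dyadic $R$ and over the stacks below the last level. Its expectation is bounded independently of $\nu$ and $N_1$. We fix phases for which it does not exceed its expectation. If $\Theta_\rho$ denotes mollification at scale $\rho$, it follows that
\begin{equation}\label{good}
\|\Theta-\Theta_\rho\|_{L^2}\lsm N_n^4\rho^{1/64},\qquad
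\|\Theta_{\rm out}-(\Theta_{\rm out})_\rho\|_{L^2}\lsm\rho^\gamma+\ell_*^\gamma,\qquad
\|\Theta_{\rm out}\|_{L^2}\lsm N_1^{-\gamma}.
\end{equation}

\subsection{Regularity of the ideal scalar}

\begin{lem}\label{lem:reg}
For every $t$ we have $\|\delta_h\bar\theta(t)\|_{L^1(|x_2|\leq2)}\lsm|h|^\gamma+\ell_*^\gamma$.
\end{lem}

\begin{proof}
We claim that a stack of level $n<n_*$ contributes $\lsm N_n^C|h|^\gamma$. We may assume that $|h|\leq N_n^{-10}$. By symmetry between $x$ and $x+h$, it suffices to integrate over points $x$ on crossing streamlines.

Call a row \emph{resolved} if $\ell_R\geq|h|^{1/2}$. In each block the unresolved rows lie in two strips of width $\lsm|h|^{1/16}$. We discard the points within distance $2|h|^{1/2}$ of these strips or of the edges of the stack. We also discard the points where $d_R\leq|h|^{1/4}$ for some resolved row. By \eqref{area}, the discarded set has area $\lsm A|h|^\gamma$.

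For a remaining point $x$, the label changes by $O(|h|)$ along the segment from $x$ to $x+h$. Hence $d_R\geq|h|^{1/4}/2$ on this segment for all resolved rows. For almost every such $x$, the point $x+h$ is then on a crossing streamline as well. By Lemma~\ref{lem:delay}, each resolved $\tau_R$ changes by $O(|h|^{3/4})$ along the segment. By the same lemma and \eqref{area}, the unresolved $\tau_R$ have total $L^1$ norm $\lsm A|h|^{1/2}$.

The entrance coordinates of $x$ and $x+h$ thus differ by $O(A|h|^{1/2})$ in $L^1$. Take $\rho=|h|^{1/4}$. The function $\Theta_\rho$ has Lipschitz constant $O(1/\rho)$, and $\Theta-\Theta_\rho$ is controlled by \eqref{area} and \eqref{good}. This proves the claim. The same splitting treats the buffers and the region above the front. Below the front $\bar\theta$ is a fixed smooth function.

The levels from $n$ onward have area $\lsm\ell_n^{1/16}$. For every $n\leq n_*$, the norm in question is therefore $\lsm N_n^C|h|^\gamma+\ell_n^{1/16}+\ell_*^\gamma$. Choose $n$ as large as possible with $N_n^C\leq|h|^{-\gamma/2}$, and use $N_{n+1}\leq N_n^2$. The constant in this lemma may depend on $N_1$, but the exponent does not.
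\end{proof}

\subsection{Approximation by a viscous scalar}\label{sec:approx}

We construct a continuous version $\tilde\theta$ of $\bar\theta$, with $|\tilde\theta|\leq1$. It starts from $\Theta_{\rm in}$ and follows the same rules in the stacks and the gaps, now including those of the last level. In each buffer it interpolates, linearly in $x_2$, between the incoming function $\tilde\Theta$ and a modified function. With $\rho=\ell_*^{400}$, the modified function is defined as follows.
\begin{itemize}
\item Before a stack of level $n<n_*$ it is $\chi\tilde\Theta_\rho$. Here $\chi$ is a Lipschitz function of the label, equal to $0$ where $\min_Rd_R\leq\ell_*$ and to $1$ where $\min_Rd_R\geq2\ell_*$.
\item Before a stack of the last level it is $\chi\tilde\Theta$, with the thresholds replaced by $1/B$ and $2/B$, where $B=B_{n_*}$.
\item In the final buffer it is $\tilde\Theta_\rho$.
\end{itemize}
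The cutoffs make $\tilde\theta$ vanish near the separatrices, and we extend it by zero to the streamlines that do not cross.

All these operations are contractions on $L^2(\T^2)$. By \eqref{good}, each of them changes the corresponding ideal function by $O(\ell_*^\gamma)$. There are $O(\log\log(1/\ell_*))$ of them. Hence $\|\tilde\Theta-\Theta\|_{L^2}\lsm\ell_*^\gamma$ at both edges of every buffer. By \eqref{area},
\begin{equation}\label{tilde}
\sup_t\|\tilde\theta-\bar\theta\|_{L^1(|x_2|\leq2)}\lsm\ell_*^\gamma .
\end{equation}

Let $\mathcal G$ be the union of the gaps. In the sense of distributions,
\[
\pr_t\tilde\theta+\bar v\cdot\nb\tilde\theta=\nu\operatorname{div}(1_{\mathcal G}\nb\tilde\theta)+\mathcal S .
\]
The measure $\mathcal S$ consists of the interpolation terms in the buffers and the fluxes $\nu\pr_2\tilde\theta$ on the edges of the gaps. We claim that, on $0\leq t\leq1$ and $|x_2|\leq2$,
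\begin{equation}\label{errors}
|\mathcal S|+\nu\iint_{\mathcal G^c}|\nb\tilde\theta|^2\lsm\ell_*^\gamma ,
\end{equation}
where $|\mathcal S|$ is the total variation.

Outside the last level and its final buffer, Lemma~\ref{lem:delay} gives $|\nb\tilde\theta|\lsm\ell_*^{-C}$, with $C$ independent of $K$. This is harmless for large $K$.

Within the last level, each gap produces a function with $\|\nb\tilde\Theta\|_{L^2}\lsm(\nu L)^{-1/2}$. On the support of $\chi$, the following stack increases gradients by a factor $O(B^5)$, and it is crossed in time $O(B^4\ell_*^{1/8})$. The stack and its adjacent buffers therefore contribute at most a constant times
\[
B^{14}\ell_*^{1/8}/L\leq\ell_*^{1/16-14/1000}.
\]
The interpolation terms in $\mathcal S$ are $O(\ell_*^\gamma)$ by the preceding paragraph. Since $|\mu|\lsm|k|$, the fluxes are $O(\nu^{1/2}\ell_*^{-C})$. This proves \eqref{errors}.

We now pass to the torus. Let $\ep'>0$ be small, and take $N_1$ so large that the front lies in $0\leq x_2\leq\ep'$. Choose a smooth function $0\leq\psi\leq1$, supported in $(-1+2\ep',2\ep')$ and equal to one on $[-1+3\ep',\ep']$. For $0\leq t\leq1-3\ep'$, the function $\psi(x_2-t)$ equals one on the front and vanishes on its nonzero integer translates. It is thus transported by $\bar v$.

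We multiply $\bar\theta$ and $\tilde\theta$ by $\psi(x_2-t)$ and periodize them, keeping their names. Lemma~\ref{lem:reg}, \eqref{tilde} and \eqref{errors} remain true, with constants that depend on $\ep'$.

Let $v$ be given by the Main Lemma, and put $w=v-\bar v$. Let $\theta$ solve \eqref{AD} with $\theta(0)=\tilde\theta(0)$. Then $|\theta|\leq1$, and $e=\theta-\tilde\theta$ satisfies
\[
\pr_te+v\cdot\nb e=\nu\Delta e+\nu\operatorname{div}(1_{\mathcal G^c}\nb\tilde\theta)-\operatorname{div}(w\tilde\theta)-\mathcal S .
\]
Test this equation with $\bar e$, the complex conjugate of $e$, and use $|e|\leq2$. By \eqref{errors} and \eqref{shadow},
\begin{equation}\label{final}
\sup_t\|e\|_{L^2}^2+\nu\iint|\nb e|^2\lsm\nu\iint_{\mathcal G^c}|\nb\tilde\theta|^2+\frac1\nu\iint|w|^2+|\mathcal S|\lsm\ell_*^\gamma+\nu^{1/5}\lsm\nu^\gamma .
\end{equation}

\subsection{The energy profile and the inviscid limit}

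\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $|h|\geq\nu^2$, Lemma~\ref{lem:reg}, \eqref{tilde} and \eqref{final} give $\|\delta_h\theta(t)\|_{L^1}\lsm|h|^\gamma$.

For smaller $h$ we use parabolic smoothing. Since $v$ is bounded, $\frac d{dt}\|\nb\theta\|_{L^2}^2\lsm\nu^{-1}\|\nb\theta\|_{L^2}^2$. Also $\nu\iint|\nb\theta|^2\leq1$. Together these give $\|\nb\theta(t)\|_{L^2}\lsm1/\nu$ for $t\geq\nu$. Hence $\|\delta_h\theta(t)\|_{L^1}\lsm|h|^{1/2}$ for $|h|\leq\nu^2$ and $t\geq\nu$.

By \eqref{vreg} and \eqref{shadow}, $v$ is bounded and $\|\delta_hv(t)\|_{L^1}\lsm|h|^{1/2}$. Define
\[
u^\nu(t,x)=\big(v-e_2,\ 2\operatorname{Re}\theta\big)(t+\nu,\ x_1,\ x_2+t).
\]
By Galilean invariance this is a smooth solution of \eqref{NS}. Interpolation between $L^1$ and $L^\infty$ gives the first two bounds in \eqref{main}, with $\sigma=\gamma/3$. This exponent does not depend on $\ep'$ or $N_1$.

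It remains to compute the energy. Below the front, $2\operatorname{Re}\bar\theta=2\psi(x_2-t)\cos(4\pi N_1x_1)$, which has energy $1-t+O(\ep')$. The front contributes $O(\ep')$, including the energy of $\bar v-e_2$. By \eqref{area} and \eqref{good}, the region above the front contributes $O(N_1^{-\gamma})$. The errors $v-\bar v$ and $\theta-\bar\theta$ tend to zero in $L^\infty_tL^2_x$. We choose $\ep'$ small compared with $\ep$, then $N_1$ large, and then $\nu_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The family is bounded in $L^\infty_{t,x}\cap L^\infty_tB^\sigma_{3,\infty}$, and $\pr_tu^\nu$ is bounded in $L^\infty_tH^{-2}$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges in $C_tL^p_x$ for all $p<\infty$. The pressures converge too, by the Calder\'on--Zygmund inequality. The limit is a weak Euler flow obeying \eqref{main}.

Passing to the limit in the local energy identity of \eqref{NS} gives \eqref{LEI}, with $D=\lim\nu|\nb u^\nu|^2$. This measure is nonzero by the energy estimate in \eqref{main}.

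Finally, $\nu\iint|\nb v|^2\lsm\nu\ell_*^{-C}\to0$. By \eqref{errors} and \eqref{final}, also $\nu\iint_{\mathcal G^c}|\nb\theta|^2\to0$. The gaps shrink to the line $x_2=H$, where $H$ is the total width of the infinite sequence of four-stack levels. After the change of frame, $D$ is supported on the plane $x_2=H-t$.
\end{proof}

\end{document}
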